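\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\mc}{\mathrm{mc}}
\renewcommand{\sp}{\mathrm{sp}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}

\title{Exact exponents for MaxCut in $H$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{surplus} of a graph with $m$ edges is the amount by which its largest cut exceeds $m/2$. Alon, Krivelevich and Sudakov asked for the order of magnitude of $\sp(m,H)$, the minimum surplus of an $H$-free graph with $m$ edges. This is known for only a few families of graphs $H$, all with exponent at least $4/5$. We obtain tight bounds below this value.
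\begin{enumerate}[label=\rm(\roman*)]
\item For every large $t$, the complete multipartite graphs $H=K_{1,3,t}$, $K_{2,2,t}$ and $K_{1,1,2,t}$ satisfy $\sp(m,H)=\Theta(m^{5/7})$.
\item For every rational $\alpha\in[5/7,4/5]$ there is a graph $H$ with $\sp(m,H)=\Theta(m^{\alpha})$.
\item There are strongly regular graphs with arbitrarily large degree $d$, bounded clique number and smallest eigenvalue $-\Theta(d^{1/3})$.
\end{enumerate}
In particular, the conjecture of Alon, Bollob\'as, Krivelevich and Sudakov that the exponent always exceeds $3/4$ fails, and we find the correct order of magnitude for infinitely many counterexamples. The extremal graphs are Cayley graphs of $\mathbb{Z}_4^k$, defined by a random self-dual subspace of a finite field, and their induced subgraphs.
\end{abstract}

\section{Introduction}

For a graph $G$, let $\mc(G)$ be the largest number of edges between the two classes of a bipartition of $V(G)$. A random bipartition separates half of the edges on average, so the quantity of interest is the \emph{surplus} $\sp(G)=\mc(G)-e(G)/2$. Edwards~\cite{Edwards} proved that a graph with $m$ edges has surplus $\Omega(\sqrt m)$, and complete graphs have no more than this. Erd\H{o}s and Lov\'asz (see~\cite{Erdos}) began the study of how much is gained by excluding a fixed subgraph~$H$. We write $\sp(m,H)$ for the smallest surplus of an $H$-free graph with $m$ edges.

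Alon, Krivelevich and Sudakov~\cite{AKS} posed the problem of finding the order of magnitude of $\sp(m,H)$ for each $H$. If $\sp(m,H)=\Theta(m^\alpha)$, we call $\alpha$ the \emph{surplus exponent} of~$H$. Alon~\cite{Alon} showed that the triangle has surplus exponent $4/5$. The same value occurs for a non-trivial forest with an added dominating vertex and for $K_{3,t}$ with $t\ge3$~\cite{AKS}, and for even wheels~\cite{DHLZ}. The exponent of $K_{2,t}$ is $5/6$ for $t\ge 2$~\cite{AKS}. That of the cycle $C_r$ is $\frac{r+1}{r+2}$ when $r\in\{4,6,10\}$~\cite{AKS} and, by a theorem of Glock, Janzer and Sudakov~\cite{GJS}, when $r$ is odd. See~\cite{BJS} for short proofs of many of these lower bounds. To our knowledge, the literature contains no graph whose surplus exponent has been determined and is smaller than $4/5$.

In all of these results the extremal graph is optimally pseudorandom: it has degree $d$, and its non-trivial eigenvalues are $O(\sqrt d)$. The main conjectures in the area say that one cannot do better than such graphs. Alon, Bollob\'as, Krivelevich and Sudakov~\cite{ABKS} conjectured that for every $H$ there is $\varepsilon>0$ with
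\begin{equation}\label{eq:ABKS}
\sp(m,H)=\Omega(m^{3/4+\varepsilon}).
\end{equation}
Carlson, Kolla, Li, Mani, Sudakov and Trevisan~\cite{CKLMST} made the stronger conjecture that an $H$-free $d$-degenerate graph with $m$ edges has surplus $\Omega_H(m/\sqrt d)$. The known lower bounds are much weaker. It was shown in~\cite{GJS} that $\sp(m,K_r)=\Omega_r(m^{\frac12+\frac{3}{4r-2}})$. The first exponent above $1/2$ which is independent of $r$ is due to Zhang~\cite{Zhang}, and after improvements in~\cite{JMTZ,JTY}, Yip~\cite{Yip} reached $0.614-o(1)$. Already for $K_4$ there is a gap between the lower bound $\Omega(m^{5/7})$ from~\cite{GJS} and the upper bound $O(m^{7/9})$ of Han, Ihringer and Van Maldeghem~\cite{HIV}.

In this paper we determine surplus exponents throughout the interval $[5/7,4/5]$. It turns out that general lower bounds which fall short of~\eqref{eq:ABKS} are in fact tight.

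\subsection{Complete multipartite graphs}

The \emph{join} $G_1\vee G_2$ is the disjoint union of $G_1$ and $G_2$ together with all edges between them, and $\overline{K_t}$ is the edgeless graph on $t$ vertices.

\begin{theorem}\label{thm:multipartite}
There is a constant $t_0$ such that the following holds for all $t\ge t_0$. If $J$ is a graph on four vertices which is neither edgeless nor complete, then
\[
\sp(m,J\vee\overline{K_t})=\Theta_t(m^{5/7}).
\]
In particular, each of $K_{1,3,t}$, $K_{2,2,t}$ and $K_{1,1,2,t}$ has surplus exponent $5/7$.
\end{theorem}

For the lower bound we show that $\sp(m,H)=\Omega(m^{5/7})$ whenever $H$ has a vertex $v$ with $\sp(m,H-v)=\Omega(m^{4/5})$. This includes the bound for $K_4$ quoted above, which Glock, Janzer and Sudakov~\cite{GJS} asked to improve. Theorem~\ref{thm:multipartite} shows that an improvement must use more about a triangle-free neighbourhood than Alon's bound on its surplus.

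\subsection{Rational exponents}

Our second result gives a dense set of surplus exponents on both sides of $3/4$.

\begin{theorem}\label{thm:rational}
For every rational $\alpha\in[5/7,4/5]$ there is a tripartite graph $H$ such that $\sp(m,H)=\Theta(m^\alpha)$.
\end{theorem}

The graphs $H$ are obtained by adding a dominating vertex to a bipartite graph~$B$. Deng, Hou, Lin and Zeng~\cite[Theorem~2.1]{DHLZ} proved that if $\rho\ge2$ and the Tur\'an number of $B$ satisfies $\ex(n,B)=O(n^{2-1/\rho})$, then
\begin{equation}\label{eq:DHLZ}
\sp(m,K_1\vee B)=\Omega\big(m^{\frac{\rho+2}{2\rho+1}}\big).
\end{equation}
As $\rho$ goes from $2$ to $3$, the exponent decreases from $4/5$ to $5/7$. We prove a matching upper bound in this range for a large class of graphs~$B$.

We use the terminology of Bukh and Conlon~\cite{BC}. A \emph{rooted graph} is a graph $F$ with a set $R\subsetneq V(F)$ of \emph{roots}. For a set $S$ of unrooted vertices, let $e_S$ be the number of edges with at least one end in~$S$. The \emph{density} of $F$ is the value $\rho$ of $e_S/|S|$ at $S=V(F)\setminus R$, and $F$ is \emph{balanced} if $e_S\ge\rho|S|$ for all $S\subset V(F)\setminus R$. The \emph{power} $F^t$ consists of $t$ copies of $F$ which share their roots and are otherwise disjoint.

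\begin{theorem}\label{thm:rooted}
Let $F$ be a balanced rooted graph of density $\rho\in[2,3]$ whose unrooted vertices induce a forest. Then for every sufficiently large $t$,
\[
\sp(m,K_1\vee F^t)=O_F\big(m^{\frac{\rho+2}{2\rho+1}}\big).
\]
\end{theorem}

For example, let $k\ge4$ and let $F$ be obtained from the star with $k$ leaves by attaching two new roots to each leaf. This tree is balanced with density $\rho=3k/(k+1)$, and Conlon and Janzer~\cite{CJ} showed that $\ex(n,F^t)=O(n^{2-1/\rho})$. So for large $t$ the surplus exponent of $K_1\vee F^t$ is $\frac{5k+2}{7k+1}$. This equals $3/4$ for $k=5$ and is smaller for all $k\ge 6$. Theorem~\ref{thm:rational} follows in the same way, using the rooted graphs from the recent proof of the rational exponents conjecture for Tur\'an numbers~\cite{AB,CJJ}.

\subsection{Strongly regular graphs and cliques}

It was suggested in~\cite{GJS} that a counterexample to~\eqref{eq:ABKS} might be found among strongly regular graphs with many triangles. All our upper bounds come from a single family of this kind.

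\begin{theorem}\label{thm:srg}
There is a constant $t_0$ such that for every sufficiently large power $q$ of $2$, there is a strongly regular graph with $q^4$ vertices, degree $q^3-q$ and smallest eigenvalue $-q$, in which any four vertices that span at least one edge have fewer than $t_0$ common neighbours.
\end{theorem}

These graphs are $K_{t_0+4}$-free and, in terms of their degree $d$, have surplus $O(m/d^{2/3})$. So the conjecture of Carlson et al.\ fails by a polynomial factor. We have not computed $t_0$, but a simpler version of the argument gives an explicit bound for each clique.

\begin{theorem}\label{thm:cliques}
For every $r\ge6$, we have $\sp(m,K_r)=O_r\big(m^{\frac{5r-10}{7r-17}}\big)$. In particular, \eqref{eq:ABKS} fails for $H=K_{11}$.
\end{theorem}

\medskip
\noindent\textbf{Notation:} We write $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$, and $G[U]$ for the subgraph induced by~$U$. Subscripts on Landau symbols indicate what the implicit constants may depend on, and are dropped for parameters that have been fixed. All fields have characteristic~$2$. The words subspace, span, dimension and linearly independent always refer to~$\bF_2$.

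In Section~\ref{sec:main} we define the graphs, develop the tools for counting their subgraphs and prove Theorem~\ref{thm:srg}. Theorem~\ref{thm:multipartite} is proved in Section~\ref{sec:multipartite}, Theorems~\ref{thm:rational} and~\ref{thm:rooted} in Section~\ref{sec:rational}, and Theorem~\ref{thm:cliques} in Section~\ref{sec:cliques}.

\section{Main ideas and a first application}\label{sec:main}

Graphs with the parameters in Theorem~\ref{thm:srg} are easy to find. Join two points of an affine plane of order $q^2$ if the line through them has one of $q$ prescribed directions. The smallest eigenvalue is $-q$ because the edges are partitioned into cliques, with $q$ cliques at each vertex. Of course, these cliques contain every fixed graph. We use graphs whose adjacency matrix splits into cliques only after a Fourier transform. They depend on a subspace $L$ of a finite field, and their spectrum is the same for every self-dual~$L$. We then choose $L$ at random, in a way that allows us to apply the random algebraic method of Bukh~\cite{Bukh} and Bukh and Conlon~\cite{BC}.

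\subsection{Preliminaries}

If $A$ is the adjacency matrix of $G$, then the cut given by $\sigma\in\{-1,1\}^{V(G)}$ has size $e(G)/2-\sigma^TA\sigma/4$. This gives the standard bound
\begin{equation}\label{eq:eigenvalue}
\sp(G)\le|\lambda_{\min}(G)|\,|G|/4.
\end{equation}
Our constructions exist only for a sparse set of sizes. The next lemma shows that this is enough.

\begin{lemma}\label{lem:interpolate}
Let $H$ be a connected graph with at least two edges, and let $B>1$ and $\alpha>0$. Suppose that for every large $j$ there is an $H$-free graph $G_j$ with $e(G_j)=\Theta(B^j)$ and $\sp(G_j)=O(B^{\alpha j})$. Then $\sp(m,H)=O(m^\alpha)$.
\end{lemma}

\begin{proof}
Start from the largest $j$ with $e(G_j)\le m$ and go through the available indices in decreasing order. Each time, add as many disjoint copies of $G_j$ as possible without exceeding $m$ edges in total. Since $e(G_{j+1})=O(e(G_j))$, each $G_j$ is used $O(1)$ times. At the end $O(1)$ edges are missing, and we add them as isolated edges. The resulting graph is $H$-free. Its surplus is the sum of the surpluses of its components, which is $O(m^\alpha)$ by summing a geometric series.
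\end{proof}

We also need the following consequence of the Lang--Weil bound; see~\cite[Lemma~2.7]{BC}.

\begin{lemma}\label{lem:LW}
For every $M$ there is $C$ with the following property. Over any finite field $\bF$, a system of at most $M$ polynomial equations of degree at most $M$ in at most $M$ variables has either at most $C$ or at least $|\bF|/2$ solutions.
\end{lemma}

The lemma remains true if the variables and coefficients lie in extensions of $\bF$ of bounded degree, as one sees by expanding in a basis over~$\bF$. We may also allow conditions of the form $f\ne0$, by introducing a new variable $w$ and the equation $fw=1$. This does not change the number of solutions.

\subsection{The graphs and their spectrum}

From now on, $q$ is a power of $2$ and $\bK=\bF_{q^2}$. Let $\Tr\colon\bK\to\bF_2$ be the trace, and recall that $\Tr(x^2)=\Tr(x)$. A subspace $L\subset\bK$ is \emph{self-dual} if it equals its orthogonal complement with respect to the non-degenerate bilinear form $\Tr(xy)$. In this case $|L|=q$. Also $1\in L$, because $\Tr(1\cdot h)=\Tr(h\cdot h)=0$ for every $h\in L$.

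Let $V=\bK^2$, and call the sets $\{x\}\times\bK$ \emph{fibres}. For vertices $v=(x,y)$ and $v'=(x',y')$ in different fibres, define the \emph{label}
\[
\ell(v,v')=\frac{y+y'+xx'+x^2}{(x+x')^2}.
\]
Then $\ell(v,v')+\ell(v',v)=1$. For a self-dual $L$, let $G_L$ be the graph on $V$ in which $v$ and $v'$ are adjacent if they lie in different fibres and $\ell(v,v')\in L$. This relation is symmetric since $1\in L$.

The operation $(x,y)+(x',y')=(x+x',y+y'+xx')$ makes $V$ the additive group of a Galois ring of characteristic~$4$, and $G_L$ is its Cayley graph with connection set $\{(z,hz^2):z\ne0,\ h\in L\}$. Strongly regular Cayley graphs of this type were studied in~\cite{CRX,HLX}, and the underlying structure is that of the Kerdock codes (see~\cite{dCvD}). So we do not claim the next lemma as new. Our contribution is the control of small subgraphs in the subsections that follow.

\begin{lemma}\label{lem:spectrum}
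For every self-dual $L$, the graph $G_L$ is strongly regular of degree $q^3-q$, and its other eigenvalues are $q^2-q$ and $-q$.
\end{lemma}

\begin{proof}
The neighbours of $(x,y)$ are the $q(q^2-1)$ vertices
\[
\big(x',\ y+x(x+x')+h(x+x')^2\big),\qquad x'\ne x,\ h\in L.
\]
Let $A$ be the adjacency matrix and let $\chi(z)=(-1)^{\Tr(z)}$. The space of real functions on $V$ is the orthogonal sum, over $\eta\in\bK$, of the spaces of functions of the form $f(x,y)=g(x)\chi(\eta y)$. By self-duality, $\sum_{h\in L}\chi(hz)$ is $q$ if $z\in L$ and $0$ otherwise. Hence, writing $Z_\eta=\{z\in\bK:\eta z^2\in L\}$, we have
\[
(Af)(x,y)=\chi(\eta y)\cdot q\sum_{x'\in x+Z_\eta,\ x'\ne x}\chi\big(\eta x(x+x')\big)\,g(x').
\]
Since squaring is additive, $Z_\eta$ is a subspace. So $A$ acts on $g$ by a block diagonal matrix, with one block for each coset $x_0+Z_\eta$. For $a,b\in Z_\eta$ we have
\[
\Tr(\eta ab)=\Tr(\eta a^2\cdot\eta b^2)=0,
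\]
again by self-duality. Thus, for $x=x_0+a$ and $x'=x_0+b$,
\[
\chi\big(\eta x(x+x')\big)=\chi(\eta x_0a)\chi(\eta x_0b)\chi\big(\eta a(a+b)\big)=\chi(\eta x_0a)\chi(\eta x_0b).
\]
So the block is $q(\sigma\sigma^T-I)$ for a vector $\sigma$ with entries $\pm1$. Its eigenvalues are $q(|Z_\eta|-1)$, with multiplicity one, and $-q$. Finally, $Z_0=\bK$, and $|Z_\eta|=q$ for $\eta\ne0$. Therefore the degree is a simple eigenvalue and the others are $q^2-q$ and $-q$. A connected regular graph with three distinct eigenvalues is strongly regular.
\end{proof}

\begin{lemma}\label{lem:induced}
Let $L$ be self-dual, let $2\le\rho\le3$ and let $U\subset V$ have size $\Theta(q^{\rho+1})$. Then, as $q\to\infty$, the graph $G_L[U]$ has $\Theta(q^{2\rho+1})$ edges and surplus $O(q^{\rho+2})$.
\end{lemma}

\begin{proof}
Splitting the indicator vector of $U$ into its constant part and the orthogonal remainder, we get from Lemma~\ref{lem:spectrum} that
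\[
-q|U|\le 2e(G_L[U])-\frac{q^3-q}{q^4}\,|U|^2\le q^2|U|.
\]
This gives the number of edges, since $\rho\ge2$. By interlacing, the smallest eigenvalue of $G_L[U]$ is at least $-q$, and the bound on the surplus follows from~\eqref{eq:eigenvalue}.
\end{proof}

\subsection{A random self-dual subspace}\label{subsec:random}

We want $L$ to behave like a uniformly random subspace of size~$q$. In order to use Lemma~\ref{lem:LW}, we also want it to be defined by an equation of bounded degree.

Let $\tr\colon\bF_q\to\bF_2$ be the trace and fix $\theta\in\bK$ with $\theta+\theta^q=1$. Every element of $\bK$ can be written uniquely as $a+b\theta$ with $a,b\in\bF_q$. The traces of $1,\theta,\theta^2$ from $\bK$ to $\bF_q$ are $0,1,1$, so
\begin{equation}\label{eq:form}
\Tr\big((a+b\theta)(a'+b'\theta)\big)=\tr(ab'+a'b+bb').
\end{equation}
Given a positive integer $D$, choose $c_1,\dots,c_D\in\bF_q$ independently and uniformly at random. Define an additive map $P\colon\bF_q\to\bF_q$ by
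\[
P(b)=\sum_{i=1}^D\Big(c_ib^{2^i}+(c_ib)^{1/2^i}\Big).
\]
For all $b,\beta\in\bF_q$ we have
\begin{equation}\label{eq:adjoint}
\tr\big(\beta P(b)\big)=\sum_{i=1}^D\tr\Big(c_i\big(\beta b^{2^i}+b\beta^{2^i}\big)\Big)=\tr\big(bP(\beta)\big).
\end{equation}
Write $\wp(w)=w^2+w$ and put
\[
L=\{a+b\theta:\ \wp(a+P(b))=b\}.
\]
We call $L$ the \emph{random subspace with parameter~$D$}. Raising the condition $\wp(a+P(b))=b$ to the power $2^D$ turns it into an equivalent polynomial equation in $a$ and $b$, of degree at most $2^{2D+1}$.

\begin{lemma}\label{lem:random}
The subspace $L$ is always self-dual. Moreover, if $\Lambda\subset\bK$ is a fixed subspace of dimension $k+1$ with $1\in\Lambda$ and $2k\le D$, then
\[
\bP(\Lambda\subset L)\le 2^{k^2+k}q^{-k}.
\]
\end{lemma}

\begin{proof}
The elements of $L$ correspond bijectively to the elements $w\in\bF_q$, via $b=\wp(w)$ and $a=w+P(b)$. So $|L|=q$. By~\eqref{eq:form} and~\eqref{eq:adjoint}, the inner product of the elements given by $w$ and $w'$ is
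\[
\tr\big(w\wp(w')+w'\wp(w)+\wp(w)\wp(w')\big)=\tr\big((ww')^2+ww'\big)=0.
\]
Hence $L$ is self-dual.

Let $1,a_1+b_1\theta,\dots,a_k+b_k\theta$ be a basis of~$\Lambda$. If $b_1,\dots,b_k$ are linearly dependent, then $\Lambda$ contains an element of $\bF_q\setminus\{0,1\}$. As $L\cap\bF_q=\{0,1\}$, the probability is then zero. So assume that they are linearly independent. Since $\wp$ is two-to-one, the event $\Lambda\subset L$ leaves at most $2^k$ possible values for the vector $(P(b_1),\dots,P(b_k))$. This vector depends additively on $(c_1,\dots,c_D)$, so it is uniformly distributed on some subspace $W\subset\bF_q^k$. It suffices to show that $|W^\perp|\le2^{k^2}$, where the complement is taken with respect to the form $\sum_j\tr(\beta_j\beta'_j)$.

Let $(\beta_1,\dots,\beta_k)\in W^\perp$. By~\eqref{eq:adjoint},
\begin{equation}\label{eq:annihilator}
\sum_{j=1}^k\big(\beta_jb_j^{2^i}+b_j\beta_j^{2^i}\big)=0\qquad\text{for }1\le i\le D.
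\end{equation}
Extend $b_1,\dots,b_k$ to a basis $b_1,\dots,b_n$ of the span of all the $b_j$ and $\beta_j$. Then $n\le2k\le D$. Write $\beta_j=\sum_{h=1}^n\mu_{jh}b_h$ with $\mu_{jh}\in\bF_2$, and set $\beta_h=0$ for $h>k$. Now~\eqref{eq:annihilator} becomes
\[
\sum_{h=1}^nu_hb_h^{2^i}=0,\qquad\text{where }u_h=\beta_h+\sum_{j=1}^k\mu_{jh}b_j.
\]
The matrix $(b_h^{2^i})_{1\le i,h\le n}$ is invertible. Indeed, otherwise a non-zero polynomial $\sum_{i=1}^n\gamma_iX^{2^i}$ would vanish at all $2^n$ points in the span of $b_1,\dots,b_n$, although it is the square of a polynomial of degree at most $2^{n-1}$. So every $u_h$ is zero. Thus each of $\beta_1,\dots,\beta_k$ lies in the span of $b_1,\dots,b_k$, and $|W^\perp|\le2^{k^2}$.
\end{proof}

\subsection{Adding one vertex}

The edges of $G_L$ are far from independent, since a linear relation between labels makes one edge a consequence of others. By Lemma~\ref{lem:random}, a configuration pays a factor $1/q$ only for each new dimension spanned by its labels. The following lemma shows that configurations with few dimensions are rare enough to make up for this. The reason is that a relation is an equation over $\bK$, which has $q^2$ elements, so one relation pays for two lost dimensions.

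\begin{lemma}\label{lem:vertex}
Let $1\le k\le4$ and let $v_1,\dots,v_k\in V$ be distinct. If $k\ge2$, assume that they do not all lie in one fibre. Let $\Lambda\subset\bK$ be a subspace of dimension at most~$M$. For a vertex $v$ outside the fibres of $v_1,\dots,v_k$, put
\[
\delta(v)=\dim\big(\Lambda+\langle\ell(v_1,v),\dots,\ell(v_k,v)\rangle\big)-\dim\Lambda.
\]
Then $\sum_vq^{-\delta(v)}=O_M(q^{4-k})$, where the sum is over all such vertices~$v$.
\end{lemma}

\begin{proof}
Write $v_i=(x_i,y_i)$ and $v=(x,y)$, and let
\[
\ell_i=\ell(v_i,v)=\frac{y+y_i+x_ix+x_i^2}{(x+x_i)^2}.
\]

\medskip\noindent\textit{Claim 1. There are $O_M(q^2)$ vertices $v$ with $\delta(v)\le k-1$.}

\smallskip\noindent\textit{Proof of claim:} For such a vertex, $\sum_{i\in I}\ell_i=\lambda$ for some non-empty $I\subset[k]$ and some $\lambda\in\Lambda$. Fix $I$ and $\lambda$, and pick $i_0\in I$. At most three indices $i\in I$ have $x_i=x_{i_0}$. If there are one or three, then the sum of their numerators is $y$ plus a polynomial in~$x$. If there are two, it is a non-zero constant, because the $v_i$ are distinct. In both cases the rational function $\sum_{i\in I}\ell_i$ has a pole along the line $x=x_{i_0}$, so it is not constant. Clearing denominators in $\sum_{i\in I}\ell_i=\lambda$ therefore gives a non-zero polynomial in $x$ and $y$ of bounded degree. It has $O(|\bK|)=O(q^2)$ zeros.\hfill$\diamond$

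\medskip\noindent\textit{Claim 2. There are $O_M(1)$ vertices $v$ with $\delta(v)\le k-3$.}

\smallskip\noindent\textit{Proof of claim:} Here $k\ge3$ and $\delta(v)\le1$. So we can write
\begin{equation}\label{eq:rankone}
\ell_i=\lambda_i+\varepsilon_ih\qquad(1\le i\le k)
\end{equation}
with $h\in\bK$, $\lambda_i\in\Lambda$ and $\varepsilon_i\in\{0,1\}$, where all $\varepsilon_i$ are zero if $k=3$. Fix the $\lambda_i$ and $\varepsilon_i$, which can be done in $O_M(1)$ ways. Suppose that $i\ne j$ and $\varepsilon_i=\varepsilon_j$. Clearing denominators in the two equations~\eqref{eq:rankone} and adding them, we obtain
\begin{equation}\label{eq:pij}
p_{ij}(x)=\varepsilon_ih(x_i+x_j)^2,
\end{equation}
where
\[
p_{ij}(X)=(\lambda_i+\lambda_j)X^2+(x_i+x_j)X+y_i+y_j+(\lambda_i+1)x_i^2+(\lambda_j+1)x_j^2.
\]
This polynomial is non-zero: if $\lambda_i=\lambda_j$ and $x_i=x_j$, then it equals $y_i+y_j\ne0$.

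We first show that $x$ has at most two possible values. If there are two indices with $\varepsilon_i=\varepsilon_j=0$, or two with $\varepsilon_i=\varepsilon_j=1$ and $x_i=x_j$, then $p_{ij}(x)=0$ and we are done. Otherwise $k=4$, and after relabelling, $\varepsilon_1=\varepsilon_2=\varepsilon_3=1$ and $x_1,x_2,x_3$ are distinct. By~\eqref{eq:pij}, $x$ is then a root of
\[
\frac{p_{12}(X)}{(x_1+x_2)^2}+\frac{p_{13}(X)}{(x_1+x_3)^2},
\]
in which the coefficient of $X$ is $(x_1+x_2)^{-1}+(x_1+x_3)^{-1}\ne0$.

It remains to see that $x$ determines~$y$. If some $\varepsilon_i$ is zero, this follows from~\eqref{eq:rankone}. If not, choose $i,j$ with $x_i\ne x_j$. Then~\eqref{eq:pij} determines $h$, and~\eqref{eq:rankone} determines~$y$.\hfill$\diamond$

\medskip
The vertices with $\delta(v)=k$ contribute at most $q^{4-k}$ to the sum. By Claim~1, those with $\delta(v)\in\{k-2,k-1\}$ contribute $O_M(q^2\cdot q^{2-k})$. By Claim~2, the others contribute $O_M(1)$, which is enough because $k\le4$.
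\end{proof}

\subsection{Common neighbourhoods}

\begin{proof}[Proof of Theorem~\ref{thm:srg}]
Let $L$ be the random subspace with parameter $D=136$. In view of Lemma~\ref{lem:spectrum}, we only have to bound the common neighbourhoods in~$G_L$. Fibres are independent sets, so it suffices to consider four distinct vertices $v_1,\dots,v_4$ which do not all lie in one fibre. Fix them, and let $X$ be the number of their common neighbours.

We estimate $\bE[X^{17}]$. Let $w_1,\dots,w_{17}$ be vertices outside the fibres of the $v_i$, not necessarily distinct. For $0\le s\le 17$, let $\Lambda_s$ be the span of $1$ and the labels $\ell(v_i,w_j)$ with $i\le4$ and $j\le s$. All the $w_j$ are common neighbours exactly when $\Lambda_{17}\subset L$. Since $\dim\Lambda_{17}\le69$, Lemma~\ref{lem:random} gives
\[
\bE[X^{17}]=O\bigg(\sum_{w_1,\dots,w_{17}}\ \prod_{s=1}^{17}q^{-(\dim\Lambda_s-\dim\Lambda_{s-1})}\bigg).
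\]
We sum over $w_{17},w_{16},\dots,w_1$ in this order, each time using Lemma~\ref{lem:vertex} with $k=4$. This shows that $\bE[X^{17}]=O(1)$. By Markov's inequality, $\bP(X\ge q/2)=O(q^{-17})$. There are at most $q^{16}$ choices for $v_1,\dots,v_4$, so for large $q$ there is an $L$ for which $X<q/2$ for all of them.

Now regard a common neighbour and its four labels as unknowns, with each label written as $a+b\theta$. Then $X$ is the number of solutions of a bounded system of polynomial equations and non-equations of bounded degree over $\bF_q$ and~$\bK$. By Lemma~\ref{lem:LW} and the comment after it, $X<q/2$ implies that $X$ is at most an absolute constant.
\end{proof}

\section{Complete multipartite graphs}\label{sec:multipartite}

In this section we prove Theorem~\ref{thm:multipartite}. For the lower bound we follow the treatment of cliques in~\cite{GJS}. We use the well-known inequality $\sp(G)\ge\sum_i\sp(G[S_i])$ for disjoint vertex sets $S_i$ (see~\cite[Lemma~2.1]{GJS}), and the following three results. The first two are stated only for the parameters that we need.

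\begin{lemma}[{\cite[Lemma~3.5]{CKLMST}}]\label{lem:degenerate}
Suppose that $H$ has a vertex $v$ with $\sp(m,H-v)=\Omega(m^{4/5})$. Then every $H$-free $d$-degenerate graph with $m$ edges has surplus $\Omega_H(m/d^{2/3})$.
\end{lemma}

\begin{lemma}[{\cite[Lemma~2.5]{GJS}}]\label{lem:regularize}
There are constants $c,C>0$ such that every graph with $n_0$ vertices and average degree $d_0$ either has surplus at least $cn_0^{1/5}d_0^{7/5}$, or has an induced subgraph with $n$ vertices, average degree $d$ and maximum degree at most $Cd$, where $n^{1/5}d^{7/5}\ge cn_0^{1/5}d_0^{7/5}$.
\end{lemma}

\begin{lemma}[{\cite[Theorem~1.2]{GJS}}]\label{lem:triangles}
A graph with average degree $d$ and fewer than $d^3/12$ triangles has surplus $\Omega(d^2)$.
\end{lemma}

\begin{lemma}\label{lem:lower}
If $H$ has a vertex $v$ with $\sp(m,H-v)=\Omega(m^{4/5})$, then $\sp(m,H)=\Omega(m^{5/7})$.
\end{lemma}

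\begin{proof}
Let $G$ be an $H$-free graph with $m$ edges. By repeatedly removing vertices of degree less than $m^{3/7}$, we find a partition $V(G)=S\cup T$ such that $G[S]$ is $m^{3/7}$-degenerate and every vertex of $G[T]$ has degree at least $m^{3/7}$ in $G[T]$. If at least $2m/3$ edges join $S$ to $T$, then $\sp(G)\ge m/6$. If $G[S]$ has at least $m/6$ edges, then it has surplus $\Omega(m^{5/7})$ by Lemma~\ref{lem:degenerate}. So we may assume that $G[T]$ has at least $m/6$ edges. Its order $n_0$ and average degree $d_0$ then satisfy
\[
n_0^{1/5}d_0^{7/5}=(n_0d_0)^{1/5}d_0^{6/5}=\Omega(m^{1/5+18/35})=\Omega(m^{5/7}).
\]
By Lemma~\ref{lem:regularize}, we may further assume that $G$ has an induced subgraph $G'$ with $n$ vertices, average degree $d$ and maximum degree at most $Cd$, where $n^{1/5}d^{7/5}=\Omega(m^{5/7})$. As $nd\le2m$, this implies $d=\Omega(m^{3/7})$.

Starting from $G'$, repeat the following step for as long as possible. Find a vertex whose neighbourhood in the current graph spans at least $d^3/(32n)$ edges, and delete that neighbourhood. Suppose that there are $k$ steps. The deleted sets are disjoint and induce $(H-v)$-free graphs. So if $k\ge n/(4C^2d)$, then
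\[
\sp(G)=\Omega\Big(\frac nd\Big(\frac{d^3}{n}\Big)^{4/5}\Big)=\Omega(n^{1/5}d^{7/5})=\Omega(m^{5/7}).
\]
Otherwise, we have lost at most $k(Cd)^2\le nd/4$ edges, so the remaining graph has average degree at least $d/2$. Each of its vertices lies in fewer than $d^3/(32n)$ triangles, so it has fewer than $d^3/96=(d/2)^3/12$ triangles. By Lemma~\ref{lem:triangles}, its surplus is $\Omega(d^2)=\Omega(m^{6/7})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multipartite}]
Let $t_0$ be as in Theorem~\ref{thm:srg}, let $t\ge t_0$ and let $H=J\vee\overline{K_t}$. Since $J$ has an edge, the graphs in Theorem~\ref{thm:srg} are $H$-free. They have $\Theta(q^7)$ edges and, by~\eqref{eq:eigenvalue}, surplus at most $q^5/4$. Lemma~\ref{lem:interpolate} now gives $\sp(m,H)=O(m^{5/7})$.

Since $J$ is not complete, $H$ is a subgraph of $K_{1,1,2,t}$, and so $\sp(m,H)\ge\sp(m,K_{1,1,2,t})$. The K\H{o}v\'ari--S\'os--Tur\'an bound $\ex(n,K_{2,t})=O(n^{3/2})$ and~\eqref{eq:DHLZ} show that $\sp(m,K_{1,2,t})=\Omega(m^{4/5})$. Hence $\sp(m,K_{1,1,2,t})=\Omega(m^{5/7})$ by Lemma~\ref{lem:lower}.
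\end{proof}

\section{Rational exponents}\label{sec:rational}

To prove Theorem~\ref{thm:rooted}, we restrict $G_L$ to a random algebraic set of about $q^{\rho+1}$ vertices, and count copies of $F$ inside a neighbourhood one vertex at a time. Lemma~\ref{lem:vertex} can take four edges into account at each step, and one of these goes to the dominating vertex. The next lemma shows that the other three suffice. It is the only place where we use that the unrooted vertices induce a forest.

\begin{lemma}\label{lem:order}
Let $F$ be as in Theorem~\ref{thm:rooted} and let $S$ be a set of unrooted vertices. Then $S$ can be ordered so that
\[
\sum_{u\in S}\min\{3,d^-(u)\}\ge\rho|S|,
\]
where $d^-(u)$ is the number of neighbours of $u$ in $F$ which lie outside $S$ or precede~$u$.
\end{lemma}

\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being trivial. If some $u\in S$ has at least three neighbours outside $S$, put $u$ first and order $S\setminus\{u\}$ by the induction hypothesis. This works because $\rho\le3$. Otherwise, order the forest $F[S]$ so that each vertex has at most one earlier neighbour. Then $d^-(u)\le3$ for every $u\in S$, and the sum equals $e_S\ge\rho|S|$.
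\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}]
Let $R$ be the set of roots and write $\rho=b/a$ with positive integers $a$ and~$b$. Put
\[
N=4a(|R|+1)+1\qquad\text{and}\qquad D=2N(|F|+e(F)).
\]
All implicit constants below depend only on~$F$. Let $q_0$ be a large power of $2$ and let $q=q_0^a$. Let $L$ be the random subspace with parameter~$D$.

Identify $V=\bK^2$ with $\bF_{q_0}^{4a}$ by choosing a basis over $\bF_{q_0}$. Independently of $L$ and of each other, choose $3a-b$ uniformly random polynomials over $\bF_{q_0}$ in $4a$ variables of degree at most~$D$. Let $U\subset V$ be the set of their common zeros, so that $U=V$ if $\rho=3$. By interpolation, the values of such a polynomial at any $D+1$ distinct points are independent and uniform. Hence any $j\le D+1$ distinct vertices all lie in $U$ with probability $p^j$, where
\[
p=q_0^{b-3a}=q^{\rho-3}.
\]
In particular, Chebyshev's inequality shows that $|U|=\Theta(q^{\rho+1})$ with probability $1-o(1)$.

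Fix a vertex $z\in V$ and an injection $\phi_0\colon R\to V$ whose image avoids the fibre of~$z$. Let $E$ be the set of edges of $F$ with at least one unrooted end. A \emph{candidate} is an injection $\phi\colon V(F)\to V$ which extends $\phi_0$, avoids the fibre of $z$, and maps the two ends of each edge in $E$ to different fibres. Its \emph{labels} are the elements $\ell(z,\phi(u))$ with $u\notin R$ and $\ell(\phi(u),\phi(u'))$ with $uu'\in E$. We only consider spans that contain $1$, so the order of $u$ and $u'$ does not matter. A candidate is \emph{successful} if all its labels lie in $L$ and $\phi(u)\in U$ for every $u\notin R$. Let $X$ be the number of successful candidates.

\medskip\noindent\textit{Claim. $\bE[X^N]=O(1)$.}

\smallskip\noindent\textit{Proof of claim:} Given candidates $\phi_1,\dots,\phi_i$, let $W_i$ be the set of all images of unrooted vertices under these maps, and let $\Lambda_i$ be the span of $1$ and all their labels. Define
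\[
w(\phi_1,\dots,\phi_i)=p^{|W_i|}q^{1-\dim\Lambda_i},
\]
so that the empty sequence has weight~$1$. By Lemma~\ref{lem:random} and the choice of $D$, the probability that $\phi_1,\dots,\phi_N$ are all successful is $O(w(\phi_1,\dots,\phi_N))$. It is therefore enough to prove that for $1\le i\le N$ and any fixed $\phi_1,\dots,\phi_{i-1}$,
\begin{equation}\label{eq:step}
\sum_{\phi_i}\frac{w(\phi_1,\dots,\phi_i)}{w(\phi_1,\dots,\phi_{i-1})}=O(1).
\end{equation}
Let $S$ be the set of unrooted vertices which $\phi_i$ maps outside $W_{i-1}$. There are $O(1)$ choices for $S$ and for the restriction of $\phi_i$ to $V(F)\setminus S$, so we may fix both. The summand in~\eqref{eq:step} is then $p^{|S|}q^{-(\dim\Lambda_i-\dim\Lambda_{i-1})}$.

Order $S$ as in Lemma~\ref{lem:order}. For each $u\in S$, select $k_u=\min\{3,d^-(u)\}$ neighbours of $u$ which lie outside $S$ or precede~$u$. Starting from $\Lambda_{i-1}$, go through $S$ in order, and at $u$ adjoin the $k_u+1$ labels between $\phi_i(u)$ on one side, and $z$ and the images of the selected neighbours on the other. Let $\delta_u$ be the resulting increase in dimension. The final space is contained in $\Lambda_i$, so the summand is at most $p^{|S|}\prod_{u\in S}q^{-\delta_u}$.

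The images of the selected neighbours are distinct and avoid the fibre of~$z$. So, once the images of the vertices preceding $u$ are fixed, Lemma~\ref{lem:vertex} applies with $k=k_u+1$. It shows that the sum of $q^{-\delta_u}$ over all choices of $\phi_i(u)$ is $O(q^{3-k_u})$. Summing over the images of the vertices of $S$ in reverse order, we obtain at most
\[
O\Big(p^{|S|}\prod_{u\in S}q^{3-k_u}\Big)=O\Big(q^{\rho|S|-\sum_{u\in S}k_u}\Big)=O(1).
\]
This proves~\eqref{eq:step}.\hfill$\diamond$

\medskip
By the claim, $\bP(X\ge q_0/2)=O(q_0^{-N})$. There are at most $|V|^{|R|+1}=q_0^{N-1}$ choices for $z$ and~$\phi_0$. So for large $q_0$ we can fix $L$ and $U$ such that $|U|=\Theta(q^{\rho+1})$ and $X<q_0/2$ for every choice of $z$ and~$\phi_0$.

Treat the images of the unrooted vertices and the labels as unknowns. The definitions of the labels, membership in $L$ and membership in $U$ are polynomial equations of bounded degree. That two vertices lie in different fibres is a non-equation in~$\bK$. That they are distinct is a non-equation in $\bF_{q^4}$, which we identify with $\bK^2$. All these fields have bounded degree over $\bF_{q_0}$. Hence Lemma~\ref{lem:LW} shows that $X\le C$ for every $z$ and $\phi_0$, where $C$ depends only on~$F$.

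A copy of $K_1\vee F^t$ in $G_L[U]$ would give $t$ successful candidates with the same $z$ and~$\phi_0$. So $G_L[U]$ contains no such copy when $t>C$. By Lemma~\ref{lem:induced}, it has $\Theta(q^{2\rho+1})$ edges and surplus $O(q^{\rho+2})$. Lemma~\ref{lem:interpolate} completes the proof.
\end{proof}

For Theorem~\ref{thm:rational} we need rooted graphs of every rational density whose powers have the expected Tur\'an number. These come from the proof of the rational exponents conjecture of Erd\H{o}s and Simonovits. The solution was reported in~\cite{AB}, where it is credited to GPT-6 Astra. We use it in the rooted form given by Conlon, Janzer, Jiang, Kim, Lee, Liu, Longbrake and Yepremyan.

\begin{theorem}[{\cite[Section~2]{CJJ}}]\label{thm:turan}
For every rational $\rho>1$ there is a balanced rooted bipartite graph $F$ of density $\rho$, whose unrooted vertices induce a forest, such that $\ex(n,F^t)=O(n^{2-1/\rho})$ for every fixed~$t$.
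\end{theorem}

The forest property is read off from the construction. The graphs are built from a single rooted edge by repeatedly subdividing edges and adding new roots, and neither operation creates a cycle of unrooted vertices. Theorem~\ref{thm:turan} is not used for any of our other results.

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $\rho=(2-\alpha)/(2\alpha-1)$. This is a rational number in $[2,3]$, and $\frac{\rho+2}{2\rho+1}=\alpha$. Take $F$ from Theorem~\ref{thm:turan} and let $H=K_1\vee F^t$ with $t$ sufficiently large. Since $F^t$ is bipartite, $H$ is tripartite. We have $\sp(m,H)=\Omega(m^\alpha)$ by~\eqref{eq:DHLZ}, and $\sp(m,H)=O(m^\alpha)$ by Theorem~\ref{thm:rooted}.
\end{proof}

\section{Cliques}\label{sec:cliques}

\begin{proof}[Proof of Theorem~\ref{thm:cliques}]
Let $L$ be the random subspace with parameter $r^2$. The vertices of a clique lie in distinct fibres. By Lemma~\ref{lem:random}, vertices $v_1,\dots,v_r$ in distinct fibres form a clique in $G_L$ with probability $O_r(q^{1-\dim\Lambda})$, where $\Lambda$ is spanned by $1$ and all their labels. We sum this over $v_r,v_{r-1},\dots,v_1$. For $i\ge2$ we keep only the labels between $v_i$ and the first $\min\{4,i-1\}$ vertices, and apply Lemma~\ref{lem:vertex}. It follows that the expected number of copies of $K_r$ in $G_L$ is $O_r(q^4\cdot q^3\cdot q^2\cdot q)=O_r(q^{10})$.

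Let $\rho=3-5/(r-1)\in[2,3]$ and let $U$ contain each vertex independently with probability $p=q^{\rho-3}$. Since $p^{r-1}=q^{-5}$, the expected number of copies of $K_r$ in $G_L[U]$ is $O_r(q^5p)=O_r(q^{\rho+2})$. So there is an outcome with $O_r(q^{\rho+2})$ copies and $|U|=\Theta(q^{\rho+1})$. Delete one edge from each copy. Each deletion increases the surplus by at most $1/2$. By Lemma~\ref{lem:induced}, we are left with a $K_r$-free graph with $\Theta(q^{2\rho+1})$ edges and surplus $O_r(q^{\rho+2})$. As $\frac{\rho+2}{2\rho+1}=\frac{5r-10}{7r-17}$, the bound follows from Lemma~\ref{lem:interpolate}. For $r=11$ the exponent is $3/4$.
\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item Theorem~\ref{thm:multipartite} does not cover $K_{4,t}$. Here $\sp(m,K_{4,t})=\Omega(m^{5/7})$ by~\cite{DHLZ}, while the exponent conjectured in~\cite{AKS} is $11/14$. In the graphs of Theorem~\ref{thm:srg}, four vertices can have many common neighbours only if they lie in one fibre. However, the edges between any two fibres of $G_L$ form $q$ disjoint copies of $K_{q,q}$, so these graphs contain every fixed bipartite graph when $q$ is large.

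\item The order of $\sp(m,K_4)$ also remains open. A $K_4$-free graph with $\Theta(q^4)$ vertices, degree $\Theta(q^3)$ and smallest eigenvalue $-O(q)$ would show that the exponent $5/7$ cannot be improved. For $q=2$, the graph $G_L$ is the Shrikhande graph, which is $K_4$-free. We do not know an infinite family.

\item We have not determined the infimum of the surplus exponents over all~$H$. It would be interesting to know whether~\eqref{eq:DHLZ} is tight for some $\rho>3$. The natural extremal graph would have $q^{\rho+1}$ vertices, degree $q^\rho$ and smallest eigenvalue $-O(q)$. For $\rho=4$, such a graph without $K_{1,4,t}$ would have surplus $\Theta(m^{2/3})$.
\end{itemize}

\end{document}
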